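\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent$\triangleright$ \emph{#1.}}

\begin{document}

\title[Blow-up of small solutions to Klein--Gordon equations]{Blow-up of small solutions to semi-linear Klein--Gordon equations on a compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that small and smooth solutions of semi-linear Hamiltonian Klein--Gordon equations on compact manifolds can blow up in finite time. We construct a metric on a torus of large dimension and a nonlinearity, polynomial in the unknown, with the following property. For a dense $G_\delta$ set of masses, some data tending to $0$ in $C^\infty$ blow up shortly after the time given by the local theory. For every $s$, the same happens in $H^s$ for some non-resonant masses, for which smoother solutions exist almost globally. For systems with a smooth nonlinearity, we get blow-up for every mass, within any prescribed super-polynomial time.
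\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider the Klein--Gordon equation $\partial_t^2u-\Delta u+mu=f(x,u)$ on a compact manifold, with $m>0$ and $f=O(u^2)$. Linear waves do not decay, so the lifespan of small solutions is a delicate matter as soon as the energy does not control the nonlinearity. Birkhoff normal forms provide \emph{almost global existence}: for almost all $m$, all $r$ and all $s\geq s_0(r,m)$, data of small size $\varepsilon$ in $H^s\times H^{s-1}$ live for a time $\varepsilon^{-r}$. The method originates in dimension one \cite{Bam03,BG06}. It was extended to Zoll manifolds \cite{BDGS07}, to flat tori \cite{BFG20}, and finally to all closed manifolds by Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI}. See \cite{FM26} for lower bounds on flat tori which hold for all masses.

Bernier and Gr\'ebert \cite{BG22} set out to remove the condition $s\geq s_0$. They control the low modes of finite energy solutions for arbitrarily long polynomial times, and leave the high modes to the conservation of energy. They observe that the main limitation is the need for the energy norm to control the nonlinearity. Beyond that regime, three basic questions remained. Does almost global existence hold for \emph{all} masses? (This is asked, for Zoll manifolds, in the introduction of \cite{BDGS07}.) For non-resonant masses, does it hold at a regularity depending only on the dimension? And do small smooth solutions actually exist for all times?

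The known instability results on confined domains concern the growth of Sobolev norms, see for instance \cite{Bou96,CKSTT10,Chen26,KM26}. That such a cascade may end in a singularity is suggested by numerical experiments on anti-de Sitter space \cite{BR11}. Small data blow-up is known for Klein--Gordon equations with non-Hamiltonian derivative nonlinearities \cite{Del98,KT99}. To our knowledge, no example was known for a smooth nonlinearity $f(x,u)$ with a positive mass on a compact manifold.

In this paper we show that the answer to the three questions is negative in general.

\subsection{Main result}
Let $\T=\R/2\pi\Z$. We equip $\T^d$ with a smooth Riemannian metric, whose Laplace--Beltrami operator is $\Delta$, and we consider real solutions of
\begin{equation}\label{KG}\tag{KG}
\partial_t^2u-\Delta u+mu=g(x)\,u^p+u^{2p},\qquad x\in\T^d.
\end{equation}
Smooth data generate a unique maximal smooth solution. If its lifespan is finite, then it is unbounded, and we say that it \emph{blows up}. We denote by $T_s(\varepsilon,m)$ the infimum of the forward lifespans of the smooth solutions satisfying $\|u(0)\|_{H^s}+\|\partial_tu(0)\|_{H^{s-1}}\leq\varepsilon$.

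\begin{definition}
A \emph{resonant mass of height $h$} is a positive number $m_*=h-\sqrt2\,h'$, where $h\geq2$ and $h'\geq0$ are integers.
\end{definition}

These numbers are dense in $(0,\infty)$.

\begin{theorem}\label{thm}
Let $d\geq3000$, let $p\geq100\,d$ be odd and set $r_*=(p-1)(1+15/d)$. There exist a smooth metric on $\T^d$ and $g\in C^\infty(\T^d;\R)$ such that, for every integer $s\geq2$, there is $C_s\geq1$ with the following property. If $m_*$ is a resonant mass of height $h$, then
$$
0<\varepsilon\leq h^{-C_s}\quad\text{and}\quad|m-m_*|\leq\varepsilon^{3p}\qquad\Longrightarrow\qquad T_s(\varepsilon,m)\leq\varepsilon^{-r_*}.
$$
\end{theorem}

\subsection{Comments}$\empty$

\noindent$\bullet$ \emph{Almost sharp time}: for $s>d/2$, the local theory gives $T_s(\varepsilon,m)\geq c\,\varepsilon^{-(p-1)}$. Our exponent exceeds this one only by the factor $1+15/d$, whatever $s$ is.

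\noindent$\bullet$ \emph{A single equation}: the metric and $g$ depend neither on $s$ nor on $m$. For Lebesgue almost all $m$, the almost global existence theorem of \cite{BBGI} applies to this very equation.

\noindent$\bullet$ \emph{Energy}: the equation is Hamiltonian and the quadratic part of its energy is positive definite. In our construction the low modes stay close to a free wave until the last moment. The singularity comes from a wave of very high frequency, which carries a tiny fraction of the energy.

\noindent$\bullet$ \emph{Limitations}: the metric and $g$ are built for the purpose, and we have not tried to optimize $d$ and $p$. We prove nothing about flat tori or Zoll manifolds. For the scalar equation, the masses we reach form a set of measure zero, and the case of Lebesgue almost all masses remains open.

\subsection{Applications}
We keep the metric and the function $g$ of Theorem \ref{thm}. The proofs are given in Section \ref{sec_app}.

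\subsubsection{\bf Generic masses} Almost global existence, which is typical in the sense of Lebesgue, fails for masses which are typical in the sense of Baire.

\begin{corollary}\label{cor_gen}
There is a dense $G_\delta$ subset of $(0,\infty)$ such that, for all $m$ in this set and all $s$, we have $T_s(\varepsilon,m)\leq\varepsilon^{-r_*}$ along a sequence $\varepsilon\to0$. In particular, some data tending to $0$ in $C^\infty$ generate solutions which blow up.
\end{corollary}

\subsubsection{\bf Non-resonant masses} Let $\omega_1\leq\omega_2\leq\cdots$ be the eigenvalues of $\sqrt{-\Delta+m}$. The non-resonance condition of \cite{BBGI} involves a partition of the indices into clusters $\mathcal C_k$, with $\omega_j=\Upsilon k+O(1)$ on $\mathcal C_k$ for some $\Upsilon>0$. It asks that, for every $q$, there exist $c_q,a_q>0$ such that
\begin{equation}\label{NR}
|\sigma_1\omega_{j_1}+\cdots+\sigma_q\omega_{j_q}|\geq c_q(\max_ij_i)^{-a_q}
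\end{equation}
whenever the signs $\sigma_i=\pm1$ satisfy $\sum_{j_i\in\mathcal C_k}\sigma_i\neq0$ for some $k$. It holds for almost all $m$. By \cite[Theorem 2.1 and the proof of Theorem 3.1]{BBGI}, it yields
\begin{equation}\label{AG}
\forall r,\ \exists s_0,\ \forall s'\geq s_0,\qquad T_{s'}(\varepsilon,m)\geq\varepsilon^{-r}\quad\text{for $\varepsilon$ small enough.}
\end{equation}

\begin{corollary}\label{cor_nr}
Let $s\geq2$. Every open interval of $(0,\infty)$ contains a set of masses of positive Hausdorff dimension for which \eqref{NR} and \eqref{AG} hold, whereas $T_s(\varepsilon,m)\leq\varepsilon^{-r_*}$ along a sequence $\varepsilon\to0$.
\end{corollary}

So the regularity threshold in \eqref{AG} cannot be replaced by one depending only on the manifold and on the nonlinearity, even if one only asks for the existence of the solutions.

\subsubsection{\bf Systems with an arbitrary mass} With three components, no condition on the mass prevents blow-up, and nothing better than ``$\varepsilon^{-r}$ for all $r$'' can hold for all smooth nonlinearities.

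\begin{corollary}\label{cor_sys}
Let $m>0$, and let $\mathcal T$ be a function such that $\varepsilon^r\mathcal T(\varepsilon)\to+\infty$ as $\varepsilon\to0$, for all $r$. There exist $\mathcal F\in C^\infty(\T^d\times\R^3;\R)$ with $\mathcal F=O(|\mathbf u|^{p+1})$, a sequence $\varepsilon_j\to0$, and smooth data of norm at most $\varepsilon_j$ in $H^j\times H^{j-1}$, for which the solution of
$$
\partial_t^2\mathbf u-\Delta\mathbf u+m\mathbf u=\nabla_{\mathbf u}\mathcal F(x,\mathbf u)
$$
blows up within the time $\mathcal T(\varepsilon_j)$.
\end{corollary}

Here $\mathcal F$ depends on $m$ and $\mathcal T$, and it is not analytic.

\subsection{Scheme of the proof}
The metric has an elliptic closed geodesic. When $m=m_*$, a family of Gaussian beams along it has frequencies
$$
n+\textstyle\sum_i\beta_i(q_i+\frac12)+O(n^{-\infty}),
$$
where $n$ is the longitudinal wave number and $q$ labels the transverse modes. These frequencies are \emph{linear} in $(n,q)$, and the $\beta_i$ are \emph{rationally independent}.

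The solution is the sum of a smooth background and of a much smaller beam. The background acts on the beam as a quasi-periodic potential. Since the frequencies are linear, this potential remains resonant at all scales. It raises the frequency of the beam from $\lambda^{1/s}$ to $\lambda$ and squeezes it transversally, so that its width in the $i$-th direction oscillates with period $\pi/\beta_i$. Since the $\beta_i$ are independent, there is a single moment at which the beam focuses in all directions at once. Before this moment the beam is uniformly very small, so it evolves linearly. At this moment the linear beam would be very large, and this contradicts an a priori bound satisfied by every solution which does not blow up.

Several ingredients have a history. Resonant potentials acting on equally spaced levels produce growth in \cite{Bou96,Del14,Mas21}. Normal forms near elliptic geodesics are developed in \cite{Gui96,Zel97}. Nested P\"oschl--Teller operators are familiar in superintegrability, see \cite{TTW09}. Irrationality is used to delay refocusing in \cite{DGG17}. The a priori bound is an instance of the test function method \cite{MP01}. Corollary \ref{cor_sys} uses a flat perturbation, in the spirit of \cite{Dou88}.

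\subsection{Outline of the work}
Section \ref{sec_man} contains the construction of the metric and the small divisor estimates. In Section \ref{sec_nf} we put the Laplacian in normal form near the geodesic. The background is built in Section \ref{sec_back} and the beam in Section \ref{sec_beam}. Theorem \ref{thm} is proven in Section \ref{sec_dyn} and its corollaries in Section \ref{sec_app}.

\subsection{Notations and conventions}$\empty$

\noindent$\bullet$ We set $D=d-12$ and $\gamma=6/25$. We fix distinct odd primes $\mathfrak p_0,\dots,\mathfrak p_D$ and set $\beta_i=2\sqrt{\mathfrak p_i}$. We let $\mathcal O=\Z+\sum_{i=1}^D\Z\sqrt{\mathfrak p_i}$ (note that $\mathfrak p_0$ is omitted). The \emph{size} of an element of $\mathcal O$ is the largest modulus of its coefficients. As usual $\langle t\rangle=\sqrt{1+t^2}$ and $0\in\N$.

\noindent$\bullet$ From Section \ref{sec_nf} to Section \ref{sec_dyn}, $s,m_*,h,\varepsilon,m$ are as in Theorem \ref{thm}. We define $\alpha,\kappa,\lambda$ by
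$$
\alpha=\varepsilon^{1+1/d},\qquad\kappa=\alpha^{p-1}=\lambda^{-0.15D}.
$$
Thus $\alpha\geq\lambda^{-0.0015}$, $\lambda\geq h^{C_s}$ and $|m-m_*|\leq\kappa^2$. We also set
$$
Q=\lambda^{2\gamma},\quad R=\lambda^{0.01},\quad\mathsf P=R^{\frac{D-1}2},\quad b=\mathsf P\lambda^{-\frac{D+1}4}Q^{-\frac D4}\leq\lambda^{-0.365D}.
$$
The number $b$ will be the final $L^2$ norm of the beam and $\mathsf P$ its peak amplitude.

\noindent$\bullet$ The letters $c,C$ denote positive constants independent of $m_*,\varepsilon,m$. We write $X\approx Y$ if $cY\leq X\leq CY$. We write $X\lesssim Y$, or $X=O(Y)$, if $|X|\leq h^CY$: \emph{polynomial losses in $h$ are allowed}. Only finitely many of these constants matter, and $C_s$ is chosen last. So the factors $h^C$ are smaller than any fixed positive power of $\lambda$.

\noindent$\bullet$ A function on $\T^d$ is \emph{negligible} if its $C^{2d}$ norm is $O(\lambda^{-10d})$. We set $\tilde\lambda=\lambda^{1+1/d}$ and $\nn f=\|f\|_{L^2}+\tilde\lambda^{-2d}\|f\|_{H^{2d}}$. By the Gagliardo--Nirenberg inequalities,
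\begin{equation}\label{GN}
\begin{gathered}
\|f\|_{L^\infty}\leq C\lambda^{\frac{d+1}2}\nn f,\qquad\nn{f^j}\leq C\|f\|_{L^\infty}^{j-1}\nn f,\\
\nn{f_1f_2}\leq C\max_{|a|\leq2d}\lambda^{-|a|}\|\partial^af_1\|_{L^\infty}\,\nn{f_2}.
\end{gathered}
\end{equation}

\section{The manifold and its small divisors}\label{sec_man}

\subsection{A model operator}
On $\mathcal Y=\T\times\R\times(-\frac\pi2,\frac\pi2)^D$, with coordinates $y$ and $z=(z_0,\dots,z_D)$, we set $\mathscr L_0=-\partial_y^2$ and
$$
\mathscr L_i=-\beta_i^2\partial_{z_i}^2+\frac{\mathscr L_{i-1}-\beta_i^2/4}{\cos^2z_i}\quad(1\leq i\leq D),\qquad\mathscr L=-\beta_0^2\partial_{z_0}^2+(1+z_0^2)\mathscr L_D.
$$
The coefficient of $\partial_{z_i}^2$ does not depend on $z_i$. Hence $\mathscr L=-\operatorname{div}(\mathsf a(z)\nabla)+V_0(z)$, where $\nabla=\nabla_{y,z}$ and $\mathsf a$ is a positive diagonal matrix.

\begin{lemma}\label{lem_model}
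The space $L^2(\mathcal Y)$ has an orthonormal basis of eigenfunctions $e^{iny}e_{n,q}(z)$ of $\mathscr L$, $(n,q)\in\Z\times\N^{D+1}$, with eigenvalues
$$
\Lambda(n,q)=\nu^2+2\nu\nu_0,\qquad\nu=|n|+\sum_{i=1}^D\beta_i(q_i+\tfrac12),\quad\nu_0=\beta_0(q_0+\tfrac12).
$$
\end{lemma}
\begin{proof}
Let $\nu\geq0$, $\beta>0$ and $a=\nu/\beta+1/2$, and let $C^{(a)}_q$ be the Gegenbauer polynomials. The functions $(\cos z)^aC_q^{(a)}(\sin z)$ form an orthogonal basis of $L^2(-\frac\pi2,\frac\pi2)$. They are eigenfunctions of $-\beta^2\partial_z^2+(\nu^2-\beta^2/4)/\cos^2z$ with eigenvalues $(\nu+\beta(q+\frac12))^2$. We apply this to $z_1,\dots,z_D$ successively, and we finish with the harmonic oscillator $-\beta_0^2\partial_{z_0}^2+\nu^2(1+z_0^2)$.
\end{proof}

Let $\Sigma$ be the set of these eigenvalues. Expanding in this basis, we get
\begin{equation}\label{quasi}
\|(\mathscr L-\Lambda)\psi\|_{L^2}\geq\operatorname{dist}(\Lambda,\Sigma)\,\|\psi\|_{L^2},\qquad\psi\in C_c^\infty(\mathcal Y).
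\end{equation}
If $\psi$ is $e^{iny}$ times a function of $z$, only the eigenvalues with this value of $n$ count.

\subsection{The metric}
Solving a Dirichlet problem on a small ball, we find $\delta_0\in(0,1/2)$ and a smooth function $\varphi(z)>0$ such that $\mathscr L\varphi=0$ for $|z|\leq3\delta_0$. We extend $\varphi$ and the diagonal entries of $\mathsf a$ from this ball to smooth positive functions on $\T^{D+1}$. Let $\chi:\T^{D+1}\to[0,1]$ be smooth, equal to $0$ for $|z|\leq\delta_0$ and to $1$ for $|z|\geq2\delta_0$. For a parameter $\theta\in[0,1]$, we consider on $\T\times\T^{D+1}$ the operator
$$
\mathscr P_\theta=-\varphi^{-2}\operatorname{div}\big((1+\theta\chi)\varphi^2\mathsf a\nabla\big).
$$
It is self-adjoint on $L^2(\varphi^2dy\,dz)$, and $\mathscr P_0=\varphi^{-1}\mathscr L\varphi$ for $|z|\leq3\delta_0$.

We write the points of $\T^d$ as $x=(y,z,w,\vartheta)$, where $w=(w_1,w',w'')\in\T\times\T^4\times\T^4$ and $\vartheta\in\T$. The metric is the sum of the metric with matrix $((1+\theta\chi)\mathsf a)^{-1}$ in $(y,z)$ and of
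$$
dw_1^2+|dw'|^2+2^{-1/2}|dw''|^2+\varsigma(z)^2d\vartheta^2,
$$
where $\varsigma>0$ is chosen so that the volume form is $\varphi^2dx$. \emph{Until Section \ref{sec_app}, all functions are independent of $\vartheta$.} On such functions, $-\Delta$ is the sum of $\mathscr P_\theta$ and of the Fourier multiplier in $w$ with symbol
$$
\mathsf q(k)=k_1^2+|k'|^2+\sqrt2\,|k''|^2,\qquad k=(k_1,k',k'')\in\Z^9.
$$
Given a resonant mass, we set $A=\sqrt{-\Delta+m_*}$. Note that $1/(2h)\leq m_*\leq h$. A \emph{mode} is a function $e(y,z)e^{ik\cdot w}$ with $\mathscr P_\theta e=\Lambda e$. Its frequency is $\omega=(\Lambda+\mathsf q(k)+m_*)^{1/2}$. We call it \emph{flat} if $\Lambda=0$, that is, if it depends only on $w$.

\subsection{Small divisors}

\begin{proposition}\label{prop_gap}
There exist $\theta\in[0,1]$ and $c,C>0$ such that the following holds. Let $Z\geq2$, let $m_*$ have height at most $Z$, and let $\Omega\in\mathcal O$ have size at most $Z$. For any two modes with frequencies $\omega,\omega'$, either $|\omega+\omega'-\Omega|\geq cZ^{-C}$, or $\omega+\omega'=\Omega$ and both modes are flat.
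\end{proposition}
\begin{proof}
Only frequencies $\omega,\omega'\leq CZ$ matter. We denote by $\Lambda,\Lambda'$ the associated eigenvalues of $\mathscr P_\theta$.

\step{The model eigenvalues} Suppose first that $\Lambda,\Lambda'\in\Sigma\cup\{0\}$. Then $\omega+\omega'-\Omega$ is an algebraic integer of bounded degree, whose conjugates are bounded by $CZ$. Considering its norm, we see that it either vanishes or has modulus at least $c_1Z^{-C_1}$.

It cannot vanish if $\Lambda\neq0$. Indeed, take an automorphism of $\overline{\mathbb Q}$ which changes the sign of $\sqrt{\mathfrak p_0}$ and fixes $\sqrt2,\sqrt{\mathfrak p_1},\dots,\sqrt{\mathfrak p_D}$. It fixes $\Omega$, and it changes the sign of the last term in $\omega^2=(\nu^2+\mathsf q(k)+m_*)+2\nu\nu_0$. So it strictly decreases the modulus of $\omega$, and it does not increase that of $\omega'$. This is incompatible with $\omega+\omega'=\Omega$.

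\step{Slow eigenvalues are close to the model} The ordered eigenvalues $\Lambda(\theta)$ of $\mathscr P_\theta$ are Lipschitz and nondecreasing, and the nonzero ones are bounded below. By Rellich's theorem, for almost all $\theta$ we have $\dot\Lambda=\int\chi\,\mathsf a\nabla e\cdot\nabla e\,\varphi^2$ for some real normalized eigenfunction $e$. Assume that $\Lambda\neq0$ and that $\eta:=\dot\Lambda^{1/4}\Lambda$ is small. Interpolating between $\|\chi\nabla e\|_{L^2}\leq C\dot\Lambda^{1/2}$ and $\|e\|_{H^3}\leq C\Lambda^{3/2}$, we get $\|\chi\nabla e\|_{H^1}\leq C\eta$. Hence $\|(\mathscr P_0-\Lambda)e\|_{L^2}\leq C\eta$. By the eigenvalue equation, the $H^1$ norm of $e$ on $\{|z|>2\delta_0\}$ is also at most $C\eta$. We multiply $\varphi e$ by a cutoff equal to $1$ for $|z|\leq2\delta_0$ and supported in $\{|z|<3\delta_0\}$. Then \eqref{quasi} gives $\operatorname{dist}(\Lambda,\Sigma)\leq C\eta$.

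\step{Choice of $\theta$} Fix $m_*$, $\Omega$, the two wave vectors and the ranks of $\Lambda,\Lambda'$, the two modes being not both flat. The function $F(\theta)=\omega+\omega'-\Omega$ is nondecreasing. By the two previous steps, $\dot F\geq cZ^{-C}$ almost everywhere on $\{|F|\leq\frac12c_1Z^{-C_1}\}$. So, for every $\delta>0$, the set $\{|F|\leq\delta\}$ has measure at most $C\delta Z^C$. By Weyl's law there are at most $CZ^C$ such functions $F$. We take $\delta=c_2Z^{-C_2}$, with $c_2$ small and $C_2$ large, and we sum over the integers $Z\geq2$. The excluded values of $\theta$ have measure less than $1$.
\end{proof}

From now on $\theta$, and hence the metric, is fixed.

\section{A Birkhoff normal form near the geodesic}\label{sec_nf}

Let $\mathcal W_r$ be the space of the operators on $\R^{D+1}$ which are polynomials of degree at most $r$ in $(X,\partial_X)$. We set
$$
N_i=\tfrac12(X_i^2-\partial_{X_i}^2-1),\quad H=\sum_{i=0}^D\beta_i(N_i+\tfrac12),\quad H_0=\beta_0(N_0+\tfrac12),\quad\Gamma_i=X_i\partial_{X_i}+\tfrac12.
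$$
Every $M\in\mathcal W_r$ is a finite sum of components $M^{(\ell)}\in\mathcal W_r$, $\ell\in\Z^{D+1}$, such that $[N_i,M^{(\ell)}]=\ell_iM^{(\ell)}$. The component $M^{(0)}$ is a polynomial in the $N_i$.

We denote by $\mathscr F$ the algebra of the formal series $\sum_{r\geq0}n^{-r}M_r(j)$, where $M_r$ is a polynomial of degree at most $r$ in an indeterminate $j$, with coefficients in $\mathcal W_{2r}$. In such a series, dots stand for terms with $r\geq2$.

\begin{definition}
Let $c\lambda^{1/s}\leq n\leq C\lambda$. A Schwartz function $\phi$ on $\R^{D+1}$, depending on the parameters, is \emph{admissible} (at frequency $n$) if $\|H^r\phi\|_{L^2}\lesssim n^{2\gamma r}$ for every $r\in\N$.
\end{definition}

Admissibility is preserved by the bounded functions of the $N_i$, and by $n^{-\gamma r}M$ if $M\in\mathcal W_r$. We fix a cutoff $\chi_0(z)$, equal to $1$ near $0$ and supported in $\{|z|<\delta_0\}$, and we set
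$$
\mathcal S_n\phi(z)=n^{\frac{D+1}4}\phi(X),\qquad X_i=\sqrt{n/\beta_i}\;z_i.
$$

\begin{proposition}\label{prop_nf}
There is a finite sum $\mathcal U_n=1+\sum_{r\geq1}n^{-r}U_r$, with $U_r\in\mathcal W_{4r}$, such that $\mathcal J_n=\chi_0\varphi^{-1}\mathcal S_n\mathcal U_n$ satisfies the following identities, up to negligible errors, for every admissible $\phi$. First,
\begin{equation}\label{nf1}
-\Delta(e^{iny}\mathcal J_n\phi)=e^{iny}\mathcal J_n\big((n+H)^2-H_0^2\big)\phi.
\end{equation}
Next, if $P\in\{1,z_0^2,\dots,z_D^2\}$ and $|j|\leq n^{1/4}$, then
\begin{equation}\label{nf2}
P\,\mathcal J_{n-j}\phi=\mathcal J_nM_P(n,j)\phi,
\end{equation}
where the $M_P\in\mathscr F$ are finite sums of the form
$$
M_1=1-\frac j{2n}\sum_{i=0}^D\Gamma_i+\cdots,\qquad M_{z_i^2}=\frac{\beta_i}nX_i^2+\cdots.
$$
\end{proposition}
\begin{proof}
\step{Formal normal form} Let $\mathscr L(n)$ be $\mathscr L$ with $-\partial_y^2$ replaced by $n^2$. Expanding its coefficients at $z=0$, we find that $n^{-2}\mathcal S_n^{-1}\mathscr L(n)\mathcal S_n=1+2H/n+\cdots$ belongs to $\mathscr F$.

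Let $Y_r\in\mathcal W_{2r+2}$, $r\geq1$. Commutators lower the degree by $2$, so the conjugation by $\exp(n^{-r}Y_r)$ preserves $\mathscr F$, as well as the lowest order term of each element of $\mathscr F$. It first modifies our series at order $n^{-r-1}$, by $2[H,Y_r]$. Since $\beta\cdot\ell\neq0$ for $\ell\neq0$, we can choose $Y_1,Y_2,\dots$ so as to remove all the components with $\ell\neq0$. With $\mathcal U=e^{Y_1/n}e^{Y_2/n^2}\cdots=\sum n^{-r}U_r$, we have $U_r\in\mathcal W_{4r}$ and
$$
\mathcal U^{-1}\mathcal S_n^{-1}\mathscr L(n)\mathcal S_n\mathcal U=n^2+2nH+\sum_{r\geq2}n^{2-r}Z_r(N),
$$
where the $Z_r$ are polynomials.

\step{Truncation} We truncate all the series at an order $r_0$. Since $4\gamma=1-\frac1{25}$, a term of $n^{-r}\mathcal W_{4r}$ gains a factor $n^{-r/25}$ on admissible functions. The Taylor remainders of the coefficients of $\mathscr L$ obey the same bound. The terms containing derivatives of $\chi_0$ are supported where $|X|\geq c\sqrt n$, so they are smaller than any power of $n$. Hence the formal identity holds with an error $O(n^{C-r_0/25})$ in $C^{2d}$, where $C$ does not depend on $r_0$. As $n\geq c\lambda^{1/s}$, this is negligible if $r_0$ is large in terms of $s$ and $d$.

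\step{Identification} Apply this to a fixed Hermite function of index $q$, and let $n\to\infty$. By \eqref{quasi}, the number $n^2+2n\sum\beta_i(q_i+\frac12)+\sum_{r\leq r_0}n^{2-r}Z_r(q)$ is within $C'n^{C-r_0/25}$ of some $\Lambda(n,q')$. Only finitely many $q'$ can occur. Comparing the terms of order $n$, the independence of the $\beta_i$ gives $q'=q$ for $n$ large. As $q$ and $r_0$ are arbitrary, the normal form is $(n+H)^2-H_0^2$. This proves \eqref{nf1}.

\step{Multiplication} Regard $n$ as a real variable and set, formally, $T_l=(\mathcal S_n\mathcal U)^{-1}\partial_n^l(\mathcal S_n\mathcal U)$. We have $\mathcal S_n^{-1}\partial_n\mathcal S_n=\frac1{2n}\sum\Gamma_i$, and $\mathcal U^{-1}\partial_n\mathcal U$ is a sum of conjugates of the $-rn^{-r-1}Y_r\in\mathscr F$. So $T_1=\frac1{2n}\sum\Gamma_i+\cdots\in\mathscr F$. Since $T_{l+1}=T_1T_l+\partial_nT_l$, each $T_l$ belongs to $\mathscr F$ and starts at order $n^{-l}$. We let $M_P$ be the truncation of
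$$
\mathcal U^{-1}\mathcal S_n^{-1}P\,\mathcal S_n\mathcal U\ \sum_{l\geq0}\frac{(-j)^l}{l!}T_l.
$$
Then \eqref{nf2} is Taylor's formula in $n$. Its remainder is negligible because each $j\partial_n$ gains a factor $n^{1/4-1+2\gamma}\leq n^{-1/4}$.
\end{proof}

Note that, for admissible $\phi$, we have $\|\mathcal U_n\phi-\phi\|_{L^2}\lesssim n^{-1/25}$ and
\begin{equation}\label{JH}
\|e^{iny}\mathcal J_n\phi\|_{H^r}\lesssim n^r,\qquad r\in\N.
\end{equation}

\section{The background}\label{sec_back}

\subsection{The coefficient $g$ and a free wave}
Let $\chi_1(z)$ be a cutoff equal to $1$ for $|z|\leq\delta_0$ and supported in $\{|z|<1\}$. For each integer $s\geq2$, we set $K=100s+1$, $W(\sigma)=\sin^K(2\sigma)$ and
\begin{equation}\label{Vs}
V_s=\chi_1(z)\Big[W(y-t)(1+|z|^2)+2\gamma W'(y-t)\sum_{i=1}^D\frac{z_i^2}{\beta_i}\sin(2\beta_it)\Big].
\end{equation}
This is the potential we want the beam to feel. We write it as a finite sum $\sum_{\iota\in I_s}\operatorname{Re}(G_\iota(y,z)e^{-i\Omega_\iota t})$, with disjoint index sets $I_s$. The frequencies of $W$ are nonzero even integers. So each $G_\iota$ has mean zero in $y$, and each $\Omega_\iota$ lies in $2\Z$ or in some $2\Z\pm4\sqrt{\mathfrak p_i}$. In particular we can write
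$$
\Omega_\iota=\sum_{r=1}^{(p-1)/2}2e_{\iota,r}\sqrt{P_{\iota,r}},\qquad e_{\iota,r}\in\Z,\quad P_{\iota,r}\in\{1,\mathfrak p_1,\dots,\mathfrak p_D\}.
$$
We enumerate the pairs $J=(\iota,r)$, for all $s$ together, and we choose integers $L_J>|e_J|\sqrt{P_J}$, each at least $2p$ times the previous one. We set
$$
g=\sum_{s\geq2}\epsilon_s\sum_{\iota\in I_s}\operatorname{Re}\big(G_\iota(y,z)e^{-i\Theta_\iota w_1}\big),\qquad\Theta_\iota=2\sum_rL_{\iota,r},
$$
where the $\epsilon_s>0$ decay so fast that $g$ is smooth. Let $\Pi$ be the orthogonal projection onto the functions of $w$ alone. It commutes with $A$. Since $g$ has mean zero in $y$,
\begin{equation}\label{PgP}
\Pi\,g\,\Pi=0.
\end{equation}

We now fix $s$ and $m_*=h-\sqrt2h'$. By the four squares theorem, there is $k_*=(0,k_*',k_*'')\in\Z^9$ with $|k''_*|^2=h'$ and $h+|k'_*|^2=\mathfrak p_0(2h+1)^2$. Thus
\begin{equation}\label{sector}
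m_*+\mathsf q(k_*)=H_0^2\qquad\text{on }\ker(N_0-h).
\end{equation}

\begin{lemma}\label{lem_free}
There is a real solution $\Phi(t,w)$ of $(\partial_t^2+A^2)\Phi=0$, sum of a bounded number of plane waves with bounded amplitudes, wave vectors of norm at most $Ch$ and frequencies in $\mathcal O$ of size at most $Ch$, such that $V:=p\,g\,\Phi^{p-1}$ has the following properties. Its mean in $w$ is $V_s$, and each of its nonzero frequencies $k$ in $w$ satisfies $\mathsf q(k+k_*)\geq\mathsf q(k_*)+1$.
\end{lemma}
\begin{proof}
For $J=(\iota,r)$ with $\iota\in I_s$, and for a large integer $B_J$, we choose $k'_J\in\Z^4$ with $|k'_J|^2=(P_JB_J^2-1)(L_J^2-P_Je_J^2)-h$. We set
$$
k_J^\pm=(P_JB_Je_J\pm L_J,\,k'_J,\,k''_*),\qquad\Omega_J^\pm=\sqrt{P_J}\,(L_JB_J\pm e_J).
$$
Expanding the squares gives $(\Omega_J^\pm)^2=m_*+\mathsf q(k_J^\pm)$. We can take $B_J\leq Ch$ in such a way that the $|k'_J|$ exceed $4\sqrt{\mathsf q(k_*)}+2$ and each is at least $2p$ times the previous one. Let
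$$
\Phi=2c_s\sum_{J,\pm}\cos(k_J^\pm\cdot w-\Omega_J^\pm t),\qquad\text{where}\quad p!\,c_s^{p-1}\epsilon_s=1.
$$
The frequencies of $V$ in $w$ have the form $k=\sum n_J^\pm k_J^\pm\mp(\Theta_\iota,0,0)$, with $\sum|n_J^\pm|\leq p-1$ and $\iota$ in any of the sets $I_{s'}$.

If $n_J^++n_J^-\neq0$ for some $J$, then $|k'|\geq2\sqrt{\mathsf q(k_*)}+1$ and the inequality holds. Otherwise $k=(k_1,0,0)$, where $k_1=2\sum n_J^+L_J\mp\Theta_\iota$ and $\sum|n_J^+|\leq(p-1)/2$. Then $\mathsf q(k+k_*)=\mathsf q(k_*)+k_1^2$, and the inequality holds unless $k=0$.

By lacunarity, $k_1=0$ only if $\iota\in I_s$ and $\pm n^+$ is the indicator function of the pairs $(\iota,r)$. The corresponding term of $\Phi^{p-1}$ is $(p-1)!\,c_s^{p-1}e^{\pm i(\Theta_\iota w_1-\Omega_\iota t)}$. So the mean of $V$ is $V_s$.
\end{proof}

\subsection{Nonlinear correction}
We rewrite \eqref{KG} as $(\partial_t^2+A^2)u=\mathcal N(u)$, where
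$$
\mathcal N(u)=gu^p+u^{2p}+(m_*-m)u.
$$
In the rest of this section, $T$ is any time such that $1\leq T\leq C\lambda^2/\kappa$.

\begin{lemma}\label{lem_U}
There is a smooth real function $U$ such that, for $|t|\leq T$, the error $(\partial_t^2+A^2)U-\mathcal N(U)$ is negligible and, in each $C^r(\T^d)$,
$$
U,\ \partial_tU=O(\alpha),\qquad\mathcal N'(U)-\kappa V=O(\kappa^2\lambda^2).
$$
\end{lemma}
\begin{proof}
We look for $U=\alpha\sum_{j\leq j_0}\kappa^j\Phi_j$, with $\Phi_0=\Phi$, $\Phi_{-1}=0$ and
$$
(\partial_t^2+A^2)\Phi_j=g\!\!\sum_{j_1+\dots+j_p=j-1}\!\!\Phi_{j_1}\cdots\Phi_{j_p}+\alpha\!\!\sum_{j_1+\dots+j_{2p}=j-2}\!\!\Phi_{j_1}\cdots\Phi_{j_{2p}}+\frac{m_*-m}{\kappa^2}\Phi_{j-2}.
$$
Each $\Phi_j$ will be a finite sum of terms $t^le^{-i\Omega t}F(x)$, with $\Omega\in\mathcal O$ of size at most $Ch$ and $F=O(1)$ in each $C^r$. By Proposition \ref{prop_gap}, applied with $\omega'=\omega$, a mode satisfies $|\omega^2-\Omega^2|\geq h^{-C}$ unless it is flat and $\omega=|\Omega|$. So we can invert $\partial_t^2+A^2$ in this class. The degree in $t$ does not increase on the range of $1-\Pi$, and it increases at most by one on the range of $\Pi$.

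We claim that $\deg\Phi_j\leq j/2$ and $\deg(1-\Pi)\Phi_j\leq(j-1)/2$. This holds for $j=0$, since $\Pi\Phi=\Phi$. By induction, the right hand side above has degree at most $(j-1)/2$, which gives the second bound. By \eqref{PgP}, each term of the first sum which survives the projection $\Pi$ contains a factor $(1-\Pi)\Phi_{j_i}$. So the projection of the right hand side has degree at most $(j-2)/2$, which gives the first bound.

Hence $\kappa\Phi_1=O(\kappa)$, and $\kappa^j\Phi_j=O((\kappa\lambda^2)^{j/2})$ for $j\geq2$. The error is $O((\kappa\lambda^2)^{j_0/2})$, and the lemma follows for $j_0$ large.
\end{proof}

\subsection{The linearized equation}

\begin{lemma}\label{lem_lin}
Let $f$ be a smooth real solution of $(\partial_t^2+A^2-\kappa V)f=F$ with zero data at time $-T$. Then, for $-T\leq t\leq0$,
$$
\nn{f(t)}+\lambda^{-1}\|\partial_tf(t)\|_{L^2}\lesssim\int_{-T}^t\nn{F(t')}\,dt'.
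$$
\end{lemma}
\begin{proof}
The function $\zeta=A^{1/2}f+iA^{-1/2}\partial_tf$ solves
$$
i\partial_t\zeta=A\zeta-\kappa\mathcal V(\zeta+\bar\zeta)-A^{-1/2}F,\qquad\mathcal V=\tfrac12A^{-1/2}VA^{-1/2}=\sum_\Omega e^{-i\Omega t}\mathcal V_\Omega.
$$
The sum is finite, and $\Omega\in\mathcal O$ has size at most $Ch$. By \eqref{PgP} and Proposition \ref{prop_gap}, the matrix element of $\mathcal V_\Omega$ between two modes vanishes unless $|\Omega-\omega-\omega'|\geq\delta$, where $\delta=h^{-C}$. A smooth function equal to $1/x$ for $|x|\geq1$ lies in $H^1(\R)$, so its Fourier transform is integrable. By scaling, there is $\psi$ with $\|\psi\|_{L^1}\leq C/\delta$ and $\int\psi(t)e^{itx}dt=1/x$ for $|x|\geq\delta$. We set
$$
\mathcal B(t)=\sum_\Omega e^{-i\Omega t}\int\psi(t')\,e^{it'\Omega}e^{-it'A}\mathcal V_\Omega e^{-it'A}\,dt'.
$$
This operator is $O(1)$ on $L^2$ and on $H^{2d}$, and $i\partial_t\mathcal B-A\mathcal B-\mathcal BA=\mathcal V$. Therefore $\zeta_1=\zeta+\kappa\mathcal B\bar\zeta$ satisfies $\nn{\zeta_1}\approx\nn\zeta$ and
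$$
i\partial_t\zeta_1=(A-\kappa\mathcal V)\zeta_1+F_1,\qquad\nn{F_1}\lesssim\kappa^2\nn{\zeta_1}+\nn F.
$$
The operator $\mathcal V$ is self-adjoint, and $[A^{2d},\mathcal V]=\frac12A^{-1/2}[A^{2d},V]A^{-1/2}$ has order $2d-2$. By interpolation, $\tilde\lambda^{-2d}\|[A^{2d},\mathcal V]\zeta_1\|_{L^2}\lesssim\tilde\lambda^{-2}\nn{\zeta_1}$. So $Y=\|\zeta_1\|_{L^2}+\tilde\lambda^{-2d}\|A^{2d}\zeta_1\|_{L^2}$ satisfies
$$
\dot Y\lesssim(\kappa\tilde\lambda^{-2}+\kappa^2)Y+\nn F.
$$
Since $(\kappa\tilde\lambda^{-2}+\kappa^2)T\leq C\lambda^{-2/d}$, Gr\"onwall's inequality concludes the proof.
\end{proof}

\section{Acceleration and squeezing of a beam}\label{sec_beam}

\subsection{The averaged equation}
We look for a complex approximate solution of $(\partial_t^2+A^2-\kappa V)v=0$ of the form $v(t)=\mathbf v(\tau_1+\kappa t,t)$, where
\begin{equation}\label{ansatz}
\mathbf v(\tau,t)=e^{ik_*\cdot w}\sum_{n\in\N}e^{iny}\mathcal J_ne^{-it(n+H)}\phi_n(\tau).
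\end{equation}
The $\phi_n$ and their derivatives in $\tau$ will be admissible and will lie in $\ker(N_0-h)$. By \eqref{nf1} and \eqref{sector}, the function $(\partial_t^2+A^2)v$ is obtained, up to a negligible error, by replacing $\phi_n$ in \eqref{ansatz} with
\begin{equation}\label{free}
-2i\kappa(n+H)\partial_\tau\phi_n+\kappa^2\partial_\tau^2\phi_n.
\end{equation}

On the support of $\chi_0$, the potential $V$ is a sum of terms $\mathsf c\,P(z)e^{i(jy+k\cdot w-\Omega t)}$, with $P$ as in \eqref{nf2}. Since $V=O(1)$ in each $C^r$, we have $\sum|\mathsf c|\lesssim1$, and the terms with $|j|+|k|>\lambda^{1/(5s)}$ give a negligible contribution. We discard them. By \eqref{nf2}, $Vv$ is then, up to a negligible error, the sum of the terms
\begin{equation}\label{terms}
\mathsf c\,e^{i(k+k_*)\cdot w+iny}\mathcal J_ne^{-it(n+H+\varpi)}M_P^{(\ell)}(n,j)\phi_{n-j},\qquad\varpi=\Omega-j-\beta\cdot\ell.
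\end{equation}
Note that $\varpi=0$ forces $\ell_0=0$, because $\Omega\in\mathcal O$. We call a term \emph{resonant} if $k=0$ and $\varpi=0$.

To sum the resonant terms, we replace $V$ by $V_s$ and we average in time after conjugation by $e^{itH}$. We have $e^{itH}X_ie^{-itH}=X_i\cos\beta_it-i\sin(\beta_it)\partial_{X_i}$. So the averages of $\Gamma_i$, of $X_i^2$ and of $\sin(2\beta_it)X_i^2$ are respectively $0$, $N_i+\frac12$ and $-\frac i2\Gamma_i$. Write $W(\sigma)=\sum_jW_je^{ij\sigma}$ and $\Gamma=\sum_{i=1}^D\Gamma_i$. By \eqref{Vs}, the resonant terms of $\kappa Vv$ cancel the first term of \eqref{free} if
\begin{equation}\label{aver}
-2i(n+H)\partial_\tau\phi_n=\sum_jW_j\Big(1+\frac{H+j\gamma\Gamma}n+\cdots\Big)\phi_{n-j}.
\end{equation}
The parenthesis belongs to $\mathscr F$ and commutes with $N_0$.

We introduce the unitary dilation
$$
\mathcal D_n=n^{\gamma\Gamma},\qquad\mathcal D_n\psi(X)=n^{\gamma D/2}\psi(X_0,n^\gamma X_1,\dots,n^\gamma X_D).
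$$
It maps functions which are $O(1)$ in the Schwartz space to admissible functions. We substitute $\phi_n=\mathcal D_n\psi(\tau,n)$ in \eqref{aver}. Both $(1+H/n)^{-1}$ and $\mathcal D_{n-j}\mathcal D_n^{-1}=1-j\gamma\Gamma/n+\cdots$ expand in $\mathscr F$, and \emph{the terms of order $1/n$ cancel}. After truncation, with errors controlled as in Proposition \ref{prop_nf}, we are left with
\begin{equation}\label{red}
2in\,\partial_\tau\psi(\tau,n)+\sum_jW_j\Big(1+\sum_{2\leq r\leq r_0}n^{-r}\mathcal D_n^{-1}M_r(j)\mathcal D_n\Big)\psi(\tau,n-j)=0.
\end{equation}
Here $M_r(j)\in\mathcal W_{2r}$ has degree at most $r$ in $j$ and commutes with $N_0$. Its conjugation by $\mathcal D_n$ costs at most a factor $n^{2\gamma r}$.

\subsection{A WKB solution}
Let $\xi(\sigma)=\int_0^\sigma W$. For small $\sigma>0$ and for $\mu>0$, we set
\begin{equation}\label{char}
\tau=2\mu^2\xi(\sigma),\qquad n=\mu W(\sigma).
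\end{equation}
The ratio $\tau/n^2$ is a decreasing function of $\sigma$. In logarithmic coordinates, the differential of $(\sigma,\mu)\mapsto(\tau,n)$ tends to $\left(\begin{smallmatrix}K+1&2\\K&1\end{smallmatrix}\right)$ as $\sigma\to0$. So $(\log\sigma,\log\mu)$, $(\log\tau,\log n)$ and $(\log\tau,\log\mu)$ are related by diffeomorphisms whose derivatives of all orders are bounded. We regard $\sigma,\mu$ as functions of $(\tau,n)$. Then $n\partial_n\sigma\approx\sigma$ and $-n\partial_n\mu\approx\mu$.

We work in the region $\lambda/2\leq\mu\leq4\lambda$, $\tau_0\leq\tau\leq\tau_1$, where
$$
\tau_0=\lambda^{2-(1-1/s)(K+1)/K}\geq1,\qquad\tau_1=c\lambda^2,
$$
and $c$ is small. In this region $\sigma\geq c\lambda^{-1/K}$ and $n\approx\lambda(\tau/\lambda^2)^{K/(K+1)}$. In particular $n\approx\lambda^{1/s}$ at $\tau=\tau_0$ and $n\approx\lambda$ at $\tau=\tau_1$. The phase is
$$
S(\tau,n)=n\sigma-\sqrt{2\tau\xi(\sigma)}.
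$$
By \eqref{char}, this expression is stationary in $\sigma$. Therefore
\begin{equation}\label{HJ}
\partial_nS=\sigma,\qquad2n\,\partial_\tau S+W(\sigma)=0.
\end{equation}
We call $f(\tau,n,X)$ a \emph{symbol} if it is supported in $\{\lambda\leq\mu\leq2\lambda\}$, takes its values in $\ker(N_0-h)$, and if each $(\tau\partial_\tau)^l(n\partial_n)^{l'}f$ is $O(1)$ in each Schwartz seminorm.

\begin{lemma}\label{lem_wkb}
There is a symbol $f$ such that $\psi=n^{-1}e^{-iS}f$ solves \eqref{red} up to $O(\lambda^{-20d})$ in the Schwartz space, and $\sum_n\|f(\tau_1,n)\|_{L^2}^2\approx\lambda$.
\end{lemma}
\begin{proof}
For $\psi=e^{-iS}a$, we have
$$
e^{iS(n)}\psi(n-j)=e^{ij\sigma}\,e^{i(S(n)-S(n-j)-j\sigma)}a(n-j).
$$
We expand the last two factors in powers of $j$, which is bounded here. The coefficient of $j^l$ is a sum of products of a derivative of $a$ with $q\leq l/2$ derivatives of $S$ of order at least two. Such a product has relative size $\sigma^qn^{q-l}\leq n^{-l/2}$, so the Taylor remainder is as small as we wish. Moreover
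$$
\sum_jW_j\,j^le^{ij\sigma}=(-i)^lW^{(l)}(\sigma)=O(\sigma^{K-l}).
$$
After summation in $j$, the terms of the sum in \eqref{red} thus have relative size
$$
\sigma^K(n\sigma)^{-(l-q)}(\sigma n^{1-2\gamma})^{-r},\qquad r=0\ \text{or}\ r\geq2.
$$
These bounds are stable under $\tau\partial_\tau$ and $n\partial_n$. We compute the terms with $r=0$ and $l-q\leq1$. Using \eqref{HJ}, the equation becomes
$$
2n\,\partial_\tau a+W'(\sigma)\partial_na+\tfrac12W''(\sigma)(\partial_n\sigma)\,a=\mathcal Ka.
$$
Here $\mathcal K$ is a polynomial in $n\partial_n$, $X$, $\partial_X$ which commutes with $N_0$, and its coefficients have size $\sigma^K(\sigma n^{1-2\gamma})^{-2}$.

By \eqref{char}, the vector field $\partial_\tau+\frac{W'(\sigma)}{2n}\partial_n$ annihilates $\mu$. Differentiating this identity in $n$, we see that $a_0=(-\partial_n\mu/(\lambda n))^{1/2}\approx1/n$ solves the equation without right hand side. With $a=a_0\tilde f$, and in the coordinates $(\tau,\mu)$, it remains to solve
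$$
\tau\partial_\tau\tilde f=\mathcal K'\tilde f,\qquad\mathcal K'=\frac\tau{2n}\,a_0^{-1}\mathcal Ka_0.
$$
Since $\tau\sigma^K/n\approx n\sigma$, the coefficients of $\mathcal K'$ have size $\sigma^{-1}n^{-1/25}\leq C\lambda^{-3/(100s)}$. An integration in $\log\tau$ costs a factor $C\log\lambda$. So each step of the Picard iteration, started at $\tau=\tau_0$, gains a factor $\lambda^{-1/(50s)}$ in the class of symbols. We start from $F(\mu/\lambda)$ times the Hermite function of index $(h,0,\dots,0)$, where $F\in C_c^\infty(1,2)$ is a fixed nonzero function. After a bounded number of steps, $f=na_0\tilde f$ has the required properties.
\end{proof}

From now on, we set
\begin{equation}\label{phi}
\phi_n(\tau)=b\,\lambda^{1/2}n^{-1}e^{-iS(\tau,n)}\mathcal D_nf(\tau,n),\qquad T=(\tau_1-\tau_0)/\kappa.
\end{equation}
Thus $v$ is defined on $[-T,0]$. For each $\tau$, the sum of $1/n$ over the support is bounded. So \eqref{JH} gives
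\begin{equation}\label{sizev}
\nn{\partial_\tau^l\partial_t^{l'}\mathbf v}\lesssim b\,\lambda^{1/2+l'}.
\end{equation}

\begin{proposition}\label{prop_beam}
There is a function $v^c$ such that, on $[-T,0]$,
$$
\nn{v^c}+\lambda^{-1}\nn{\partial_tv^c}\lesssim\kappa b\lambda^{1/2},\qquad\nn{(\partial_t^2+A^2-\kappa V)(v+v^c)}\lesssim\kappa^2b\lambda^{3/2}.
$$
Moreover, the Cauchy data of $v+v^c$ at time $-T$ are $O(b\lambda^{3/2})$ in $H^s\times H^{s-1}$.
\end{proposition}
\begin{proof}
It remains to remove the non-resonant terms \eqref{terms}. By \eqref{nf1}, when $\tau$ is frozen, $\partial_t^2+A^2$ acts on the profile of such a term as the operator
$$
\mathsf d=-\varpi\,(2n+2H+\varpi)+m_*+\mathsf q(k+k_*)-H_0^2,
$$
where $H_0$ takes the value $\beta_0(h+\ell_0+\frac12)$. We claim that $|\mathsf d|\geq1$. If $\varpi=0$, then $\ell_0=0$ and $k\neq0$, so this follows from \eqref{sector} and Lemma \ref{lem_free}. If $\varpi\neq0$, then $|\varpi|\geq h^{-C}$. Indeed, either $|\varpi|\geq1$, or $\varpi$ is an algebraic integer of bounded degree whose conjugates are at most $Ch$. Since $H\geq0$ and $|\varpi|\leq n$, we get $|\mathsf d|\geq h^{-C}n-h^Cn^{1/2}\geq1$.

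We let $v^c$ be $\kappa$ times the sum of the non-resonant terms, with $\mathsf d^{-1}$ inserted in front of $M_P^{(\ell)}$. As $\mathsf d^{-1}$ preserves admissibility, $v^c/\kappa$ satisfies the same Sobolev bounds as $v$. The remaining errors are $\kappa Vv^c$, the second term of \eqref{free}, the terms where a derivative falls on $\tau$ in $v^c$, and negligible terms. They are $O(\kappa^2b\lambda^{3/2})$. The last claim follows from \eqref{JH}, since $n^s\approx\lambda$ at time $-T$.
\end{proof}

\subsection{Pointwise bounds}
The width and the envelope of the beam near $t=0$ are
$$
\rho(t)=\frac{\langle Qt\rangle}{\sqrt{\lambda Q}},\qquad E(t,z)=\frac{\mathsf P}{\langle Qt\rangle^{D/2}}\Big(1+\rho^{-2}\sum_{i=1}^D\sin^2\frac{z_i}2\Big)^{-D}\Big(1+\lambda\sin^2\frac{z_0}2\Big)^{-1}.
$$
We set $c_0=\pi/(2\max\beta_i)$.

\begin{proposition}\label{prop_point}
Let $\partial^a$ be a derivative in $(t,x)$ of order at most $2d$.

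\noindent{\rm(i)} If $c_0\leq|t|\leq T$ and $\tau_0\leq\tau\leq\tau_1$, then $|\partial^a\mathbf v(\tau,t)|\lesssim\lambda^{|a|}\kappa$.

\noindent{\rm(ii)} If $|t|\leq c_0$ and $\tau_1/2\leq\tau\leq\tau_1$, then $|\partial^a\mathbf v(\tau,t)|\lesssim\lambda^{|a|}E$.
\end{proposition}
\begin{proof}
If $M\in\mathcal W_r$, then $Me^{-itH}\mathcal D_n=n^{\gamma r}e^{-itH}\mathcal D_n\tilde M$, where $\tilde M\in\mathcal W_r$ has bounded coefficients. Hence $\mathcal J_ne^{-itH}\mathcal D_nf=\chi_0\varphi^{-1}\mathcal S_ne^{-itH}\mathcal D_n\tilde f$, with $\tilde f=O(1)$ in the Schwartz space. The derivatives of this function have the same form, with other cutoffs. A derivative in $(t,z)$ costs at most a factor $n$, and a derivative in $n$ gains a factor $n^{2\gamma-1}\leq n^{-1/2}$. So it is enough to treat $a=0$.

For $1\leq i\leq D$, the action of $e^{-itH}\mathcal D_n$ in the variable $X_i$ is metaplectic. By the Iwasawa decomposition of $SL_2(\R)$, it consists of an operator $e^{-it'N_i}$, followed by a unitary dilation to the width
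$$
\delta_i=\big(n^{-2\gamma}\cos^2\beta_it+n^{2\gamma}\sin^2\beta_it\big)^{1/2}\approx n^{-\gamma}+n^\gamma|\sin\beta_it|,
$$
followed by the multiplication by a function of modulus one. The operators $e^{-it'N_i}$ are uniformly bounded on the Schwartz space. Thus, for every $l$,
\begin{equation}\label{meta}
|e^{-itH}\mathcal D_n\tilde f(X)|\lesssim\langle X_0\rangle^{-l}\prod_{i=1}^D\delta_i^{-1/2}\langle X_i/\delta_i\rangle^{-l}.
\end{equation}

\step{Proof of (i)} Let $\|\cdot\|$ be the distance to $\Z$. Schmidt's theorem \cite{Sch70} states that if $1,x_1,\dots,x_r$ are real algebraic numbers, linearly independent over $\mathbb Q$, and if $\epsilon>0$, then $\prod_i\|lx_i\|\geq c\,l^{-1-\epsilon}$ for all integers $l\geq1$.

Let $i_0\geq1$ minimize $\|\beta_it/\pi\|$ and let $l$ be the integer nearest to $\beta_{i_0}t/\pi$. If $l=0$, all the $\|\beta_it/\pi\|$ are bounded below, since $|t|\geq c_0$. Otherwise we use $\|l\beta_i/\beta_{i_0}\|\leq C\|\beta_it/\pi\|$ and Schmidt's theorem. In both cases $\prod_{i\neq i_0}|\sin\beta_it|\geq c\,T^{-1.1}$, and so $\prod_i\delta_i\geq c\,n^{\gamma(D-2)}T^{-1.1}$. Summing in $n$, we get
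$$
|\mathbf v|\lesssim b\,\lambda^{\frac12+\frac{D+1}4-\frac{\gamma(D-2)}2}T^{0.55}=\mathsf P\lambda^{\frac12-\gamma(D-1)}T^{0.55}\lesssim\lambda^{-0.1525D+2}\leq\kappa.
$$

\step{Proof of (ii)} Now $n\approx\lambda$ and $\delta_i\approx Q^{-1/2}\langle Qt\rangle$. By \eqref{phi}, \eqref{meta} and the definition of $b$,
$$
\mathbf v=\sum_ne^{i(n(y-t)-S(\tau,n))}B(n),\qquad|\partial_n^lB|\lesssim\lambda^{-\frac12-\frac l2}E\quad(l\leq2).
$$
Poisson's formula turns this sum into $\sum_{j\in\Z}\int e^{i\Psi_j}B\,dn$, with $\Psi_j=n(y-t-2\pi j)-S$. By \eqref{HJ}, $|\Psi_j''|\approx\lambda^{-1}$ and $|\Psi_j'''|\leq C\lambda^{-2}$. We integrate by parts twice with the operator $(1+\lambda\Psi_j'^2)^{-1}(1-i\lambda\Psi_j'\partial_n)$, which leaves $e^{i\Psi_j}$ invariant. Then we take $\Psi_j'$ as a new variable. This gives
$$
|\mathbf v|\lesssim\lambda^{-1/2}E\sum_j\int\frac{dn}{1+\lambda\Psi_j'^2}\lesssim\lambda^{1/2}E\int_\R\frac{dx}{1+\lambda x^2}\lesssim E.\qedhere
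$$
\end{proof}

\section{Dynamical consequence: proof of Theorem \ref{thm}}\label{sec_dyn}

Let $u$ be the solution of \eqref{KG} which has the same Cauchy data as $U+2\operatorname{Re}(v+v^c)$ at time $-T$. By uniqueness, it does not depend on $\vartheta$. By Lemma \ref{lem_U} and Proposition \ref{prop_beam}, the $H^s\times H^{s-1}$ norm of these data is $O(\alpha)$, so it is at most $\varepsilon$. Moreover
$$
T+1\leq C\lambda^2/\kappa=C\varepsilon^{-(p-1)(1+\frac1d)(1+\frac{40}{3D})}\leq\varepsilon^{-r_*}.
$$
So it is enough to prove that $u$ does not exist on $[-T,1]$. \emph{We assume that it does}, and we set $t_1=R/Q$.

\subsection{Before the focus}

\begin{lemma}\label{lem_stab}
On $[-T,-t_1]$, the error $\mathsf e=u-U-2\operatorname{Re}v$ satisfies
$$
\nn{\mathsf e}+\lambda^{-1}\|\partial_t\mathsf e\|_{L^2}\leq\kappa b\lambda^5.
$$
\end{lemma}
\begin{proof}
We argue by bootstrap, assuming that $\nn{\mathsf e}\leq\kappa b\lambda^6$. By \eqref{GN}, this implies $\|\mathsf e\|_{L^\infty}\leq\lambda^{-0.015D+13}\leq\lambda^{-30}$.

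Let $\mathsf v=2\operatorname{Re}v$ and $\mathsf m(t)=\max_{|a|\leq2d}\lambda^{-|a|}\|\partial_x^a\mathsf v(t)\|_{L^\infty}$. By Proposition \ref{prop_point}, $\mathsf m\lesssim\kappa$ on $[-T,-c_0]$, and $\mathsf m\lesssim\mathsf PR^{-D/2}=\lambda^{-0.005}$ on $[-c_0,-t_1]$. Hence
$$
\mathsf m\leq\alpha\qquad\text{and}\qquad\alpha^{p-2}\int_{-T}^{-t_1}\mathsf m\,dt\lesssim\alpha^{-1}\kappa^2T+\kappa\lesssim\kappa\lambda^3.
$$
The function $\mathsf e-2\operatorname{Re}v^c$ has zero data at time $-T$. It solves the equation of Lemma \ref{lem_lin} with
$$
F=\big[\mathcal N(U+\mathsf v+\mathsf e)-\mathcal N(U)-\mathcal N'(U)(\mathsf v+\mathsf e)\big]+(\mathcal N'(U)-\kappa V)(\mathsf v+\mathsf e)+F_0,
$$
where $\nn{F_0}\lesssim\kappa^2b\lambda^{3/2}$. The bracket is a sum of monomials in $(U,\mathsf v,\mathsf e)$, of total degree at least $p$ and of degree at least two in $(\mathsf v,\mathsf e)$. We estimate them by \eqref{GN}. We put the power of $\mathsf e$ in the norm $\nn\cdot$ if there is one, and a single factor $\mathsf v$ otherwise. With \eqref{sizev} and Lemma \ref{lem_U}, we obtain
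$$
\nn F\lesssim\alpha^{p-2}\big(\mathsf m\,b\lambda^{1/2}+\lambda^{-30}\nn{\mathsf e}\big)+\kappa^2b\lambda^{5/2}.
$$
The time integral of the right hand side is $O(\kappa b\lambda^{9/2})$. So Lemma \ref{lem_lin} and the bound on $v^c$ give the claim, and they close the bootstrap.
\end{proof}

\subsection{An a priori bound near the focus}
The next lemma only uses that $u$ is a smooth solution on $[-1,1]$. We set $\epsilon_p=2/(2p-1)\leq10^{-5}$, and we note that
\begin{equation}\label{intE}
\int_{\T^d}E\approx\frac{b^2}{\mathsf P}\langle Qt\rangle^{D/2},\qquad|t|\leq2t_1.
\end{equation}

\begin{lemma}\label{lem_apriori}
If $1/Q\leq t_2\leq t_1$, then
$$
\int_{-t_2}^{t_2}\int_{\T^d}(1+u^{2p})\,E\lesssim\lambda^{\epsilon_p}\int_{-2t_2}^{2t_2}\int_{\T^d}\rho^{-2}E.
$$
\end{lemma}
\begin{proof}
Let $\eta(t)=\eta_0(t/t_2)$, where $\eta_0:\R\to[0,1]$ is a cutoff equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $|t|\leq2t_2$, the numbers $1/t_2$, $Q/\langle Qt\rangle$ and $\sqrt\lambda$ are at most $C/\rho$. Therefore
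$$
|(\partial_t^2-\Delta+m)(\eta^{4p}E)|\lesssim\rho^{-2}\eta^{4p-2}E.
$$
We multiply \eqref{KG} by $\eta^{4p}E$ and integrate by parts. Since $gu^p+u^{2p}\geq\frac12u^{2p}-C$, we get
$$
\iint u^{2p}\eta^{4p}E\lesssim\iint\big(\eta^{4p}+|u|\,\rho^{-2}\eta^{4p-2}\big)E.
$$
By Young's inequality, the term containing $|u|$ is absorbed by the left hand side, at the price of the integral of $\rho^{-2-\epsilon_p}E$ over $\{|t|\leq2t_2\}$. We conclude using $1/\lambda\leq\rho\leq1$.
\end{proof}

\subsection{Conclusion}
We freeze the slow time, setting $v_*(t)=\mathbf v(\tau_1,t)$. By \eqref{nf1} and \eqref{sector}, $(\partial_t^2+A^2)v_*$ is negligible. In particular it is bounded by $E$ for $|t|\leq t_1$. We consider the symplectic product
$$
\mathcal Q(t)=\int_{\T^d}\big(\overline{v_*}\,\partial_tu-\partial_t\overline{v_*}\,u\big).
$$

\step{$\mathcal Q$ is large at time $-t_1$} We write $u=v_*+\overline{v_*}+U+\mathsf e+2\operatorname{Re}(v-v_*)$. The terms of \eqref{ansatz} are orthogonal, and $\partial_t$ acts on them as $-in$ up to a relative error $O(\lambda^{2\gamma-1})$. So, by Lemma \ref{lem_wkb} and \eqref{phi}, the contribution of $v_*$ has modulus $\approx\lambda b^2$. The contribution of $\overline{v_*}$ vanishes identically. That of $U$ is $O(\lambda^{-10d})$, because $U$ is smooth and $v_*$ has frequencies $\approx\lambda$ in $y$. By Lemma \ref{lem_stab} and \eqref{sizev}, the last two terms contribute $O(\kappa b^2\lambda^7)$. Hence
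\begin{equation}\label{Qlarge}
|\mathcal Q(-t_1)|\geq c\,\lambda b^2.
\end{equation}

\step{$\mathcal Q$ is almost constant} We have $\dot{\mathcal Q}=\int\big(\overline{v_*}\,\mathcal N(u)-u\,(\partial_t^2+A^2)\overline{v_*}\big)$. Using Proposition \ref{prop_point}, Lemma \ref{lem_apriori} with $t_2=t_1$, and \eqref{intE}, we get
\begin{equation}\label{Qconst}
\int_{-t_1}^{t_1}|\dot{\mathcal Q}|\,dt\lesssim\lambda^{1+\epsilon_p}\frac{b^2}{\mathsf P}\int_0^{2t_1}\langle Qt\rangle^{\frac D2-2}Q\,dt\lesssim\lambda^{\epsilon_p}R^{-1/2}\,\lambda b^2\leq\lambda^{-0.004}\,\lambda b^2.
\end{equation}

\step{$\mathcal Q$ is small at the focus} Let $\psi\in C_c^\infty(-1,1)$ be nonnegative with integral $1$. We integrate by parts to remove the time derivative from $u$. Proposition \ref{prop_point} then gives
$$
\Big|\int Q\,\psi(Qt)\,\mathcal Q(t)\,dt\Big|\lesssim\lambda Q\iint_{|t|\leq1/Q}|u|\,E.
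$$
We apply Lemma \ref{lem_apriori} with $t_2=1/Q$. As $\rho^{-2}\leq\lambda^2$, the mean of $u^{2p}$ on $\{|t|\leq1/Q\}$ with respect to the weight $E$ is $O(\lambda^{2+\epsilon_p})$. By H\"older's inequality, the mean of $|u|$ is $O(\lambda^{\epsilon_p})$. With \eqref{intE}, we obtain
$$
\Big|\int Q\,\psi(Qt)\,\mathcal Q(t)\,dt\Big|\lesssim\lambda^{\epsilon_p}\,\mathsf P^{-1}\,\lambda b^2\leq b^2.
$$
This contradicts \eqref{Qlarge} and \eqref{Qconst}, and Theorem \ref{thm} is proven.\qed

\section{Proofs of the applications}\label{sec_app}

We use Chebyshev's theorem \cite[Theorem 440]{HW}: for every real $m$, there are integers $h$ and $h'$, with $h'$ arbitrarily large, such that $|\sqrt2h'-h+m|<3/h'$. Consequently, for every $m>0$,
\begin{equation}\label{cheb}
|m-m_*|\leq5/h\quad\text{for resonant masses $m_*$ of arbitrarily large height $h$.}
\end{equation}

\subsection{Generic masses}
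\begin{proof}[\bf Proof of Corollary \ref{cor_gen}]
For an integer $j\geq2$, let $\mathcal G_j$ be the union, over all the resonant masses, of the open intervals $\{|m-m_*|<\varepsilon^{3p}\}$, where $\varepsilon=\min(1/j,h^{-C_j})$. It is open and dense in $(0,\infty)$. By Theorem \ref{thm}, if $m\in\mathcal G_j$, then $T_j(\varepsilon,m)\leq\varepsilon^{-r_*}$ for some $\varepsilon\leq1/j$. Since $T_s$ is nondecreasing in $s$, the set $\bigcap_j\mathcal G_j$ is suitable.
\end{proof}

\subsection{Non-resonant masses}

\begin{lemma}\label{lem_haus}
Let $m_1>0$ and let $I\subset[m_1,3m_1/2]$ be an interval. Assume that \eqref{NR} holds for one mass $m_0\in I$. Then it holds, with the same clusters, for all $m\in I$ outside a set of Hausdorff dimension zero.
\end{lemma}
\begin{proof}
Fix $q$. Let $F(m)=\sum_{i=1}^q\sigma_i\sqrt{\Lambda_{j_i}+m}$ be one of the small divisors of \eqref{NR}, the $\Lambda_j$ being now the eigenvalues of $-\Delta$. We claim that, for $\delta\leq1$, if $|F|\leq\delta$ on a subinterval of $I$ of length $\delta^{1/q}$, then $|F|\leq C\delta^{1/q}$ on $I$. Here $C$ depends only on $q$ and $m_1$.

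Indeed, let $m'$ be a point of this subinterval. Since $|F^{(q)}|\leq C$, the Taylor polynomial of degree $q-1$ of $F$ at $m'$ is at most $C\delta$ on the subinterval. So $|F^{(l)}(m')|\leq C\delta^{1/q}$ for $l<q$. Now
$$
\frac{F^{(l)}(m')}{l!}=\binom{1/2}l\,m_1^{-l}\,u_l,\qquad u_l=\sum_i\sigma_i\sqrt{\Lambda_{j_i}+m'}\,\Big(\frac{m_1}{\Lambda_{j_i}+m'}\Big)^l.
$$
The sequence $(u_l)$ satisfies a linear recurrence of order $q$ whose characteristic roots lie in $(0,1]$. By Newton's interpolation formula, $|u_l|\leq C\langle l\rangle^q\max_{l'<q}|u_{l'}|$. Summing the Taylor series, for $|m-m'|\leq m_1/2$, proves the claim.

Let $J=\max j_i$ and $a>qa_q$. Since $|F(m_0)|\geq c_qJ^{-a_q}$, the claim shows that, for $J$ large, the components of $\{m\in I:|F|\leq J^{-a}\}$ have length at most $J^{-a/q}$. There are at most $q$ of them. Indeed $F'$ has fewer than $q$ zeros, because the functions $(\Lambda+m)^{-1/2}$ form a Chebyshev system. For each $J$ there are at most $(2J)^q$ functions $F$. So the masses which belong to infinitely many of these sets form a set of dimension at most $q(q+1)/a$.

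A mass violating \eqref{NR} for this $q$ either belongs to this set for every $a$, or is one of the countably many zeros of the functions $F$. We let $a\to\infty$ and take the union over $q$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor_nr}]
We may assume that $s$ is an integer and that the interval $I$ is as in Lemma \ref{lem_haus}. Let $\mathcal E$ be the set of the $m\in I$ such that $|m-m_*|\leq h^{-3pC_s}$ for infinitely many resonant masses. If $m\in\mathcal E$, Theorem \ref{thm} applies along the sequence $\varepsilon=h^{-C_s}$.

We use the mass transference principle \cite{BV06}. It states that if $r_i\to0$, $0<\delta<1$, and almost every point of $I$ lies in infinitely many intervals $[x_i-r_i^\delta,x_i+r_i^\delta]$, then the points of $I$ lying in infinitely many intervals $[x_i-r_i,x_i+r_i]$ form a set of dimension at least $\delta$. By \eqref{cheb}, it gives $\dim\mathcal E\geq1/(6pC_s)$.

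Choose $m_0\in I$ for which the assumptions of \cite[Theorem 2.1]{BBGI} are verified in that paper. By Lemma \ref{lem_haus}, after removing from $\mathcal E$ a set of dimension zero, \eqref{NR} holds with the clusters of $m_0$. The other assumptions of that theorem are the Weyl law, the localization of the clusters, and tame and multilinear estimates. They are not affected by a change of mass, which moves the frequencies by bounded amounts and rescales the modes by factors bounded above and below. Hence \eqref{AG} holds.
\end{proof}

\subsection{Systems}
\begin{proof}[\bf Proof of Corollary \ref{cor_sys}]
By \eqref{cheb}, we can choose resonant masses $m_j$, $j\geq2$, of heights $h_j$, with $|m_j-m|\leq5/h_j$. We set $\varrho_j=(5/h_j)^{1/j}$. We take the $h_j$ so large that $\varrho_2\leq1$ and $\varrho_{j+1}\leq\varrho_j/10$. Let $\psi\in C_c^\infty(1/2,2)$ be equal to $1$ near $1$. The function
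$$
\mathsf n(\eta)=\sum_j(m_j-m)\,\psi(|\eta|/\varrho_j),\qquad\eta\in\mathbb C\simeq\R^2,
$$
is smooth and flat at $0$, since $|m_j-m|\leq\varrho_j^j$. For $\mathbf u=(u,\eta)$, we set
$$
\mathcal F(x,\mathbf u)=\frac{g(x)u^{p+1}}{p+1}+\frac{u^{2p+1}}{2p+1}-\frac12\,\mathsf n(\eta)\,u^2.
$$
Near the circle $|\eta|=\varrho_j$, the function $\mathsf n$ is constant and equal to $m_j-m$. So $(u,\varrho_je^{i\sqrt m\,t})$ solves the system whenever $u$ solves \eqref{KG} with mass $m_j$.

We apply Theorem \ref{thm} with $s=j$ and $\varepsilon=h_j^{-C_j}\leq\varrho_j$. We get data of norm at most $\varepsilon_j:=C\varrho_j$ in $H^j\times H^{j-1}$, where $C$ does not depend on $j$. Their lifespan is at most $2h_j^{C_jr_*}=2(5\varrho_j^{-j})^{C_jr_*}$. For fixed $j$, this is polynomial in $1/\varepsilon_j$. So it is smaller than $\mathcal T(\varepsilon_j)$ if $h_j$ has been chosen large enough.
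\end{proof}

\end{document}
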